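# Every deep-water Stokes wave is transversely unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth Stokes wave on infinitely deep water, of any amplitude, is linearly unstable to three-dimensional perturbations. Purely growing modes exist on an unbounded family of intervals of transverse wavenumbers, both with the period of the wave and with twice that period. The earlier proofs of transverse instability require small amplitude.

## 1. The problem and the result

Consider irrotational gravity waves on infinitely deep water, without surface tension. Let $x$ be the direction of propagation, $y$ the vertical, and $x_\perp$ the transverse direction. We work in the frame of the wave, in units where the period is $2\pi$ and the velocity at infinite depth is $(1,0)$. Gravity $g>0$ is then a parameter.

Let $\eta$ be smooth, even and $2\pi$-periodic, with $\eta'<0$ on $(0,\pi)$. Put $\Omega=\{y<\eta(x)\}$ and $S=\partial\Omega$. Let $Z$ map $\{w=u+iv: v<0\}$ conformally onto $\Omega$, with
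$$Z(w+2\pi)=Z(w)+2\pi,\qquad Z(-\bar w)=-\overline{Z(w)}.$$
Then $Z'$ is smooth and nonzero up to the boundary, and $Z'\to1$ as $v\to-\infty$. We have a **Stokes wave** if the flow with complex potential $w$ satisfies Bernoulli's law
$$\tfrac12|Z'|^{-2}+g\operatorname{Im}Z=\text{const}\qquad\text{on }v=0. \tag{1}$$
By Lewy's theorem, $Z$ then extends holomorphically across the real axis. This class contains the whole classical global family of Stokes waves, except the limiting wave with a corner.

On $S$, let $s$ be arclength, $n$ the upward normal, and $q$ the fluid speed. Put $a=-\partial_nP$, where $P$ is the pressure. Perturb the potential by $\Phi(x,y)e^{\lambda t}\cos kx_\perp$, and displace the surface normally by $h(s)e^{\lambda t}\cos kx_\perp$. The linearized water-wave equations are
$$
\begin{gathered}
\Delta\Phi=k^2\Phi\ \text{ in }\Omega,\qquad \Phi\to0\ \text{ as }y\to-\infty,\\
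\lambda h+\partial_s(qh)=\partial_n\Phi,\qquad \lambda\Phi+q\,\partial_s\Phi+ah=0\quad\text{on }S.
\end{gathered}\tag{2}
$$

**Theorem.** *Fix any Stokes wave and either sign $\pm$. There are numbers $k_j\to\infty$ and nonempty open intervals $I_j\subset(0,\infty)$, with $k_j$ an endpoint of $I_j$, such that the following holds. For every $k\in I_j$, problem (2) has a nonzero smooth solution with real $\lambda>0$ that is multiplied by $\pm1$ under $x\mapsto x+2\pi$.*

In particular, every Stokes wave is linearly unstable to doubly periodic perturbations with longitudinal period $2\pi$ and any sufficiently large transverse period $L$. Indeed, $(2\pi/L)\mathbb Z$ meets $I_1$ for large $L$.

### Previous results

Transverse instability of Stokes waves was found numerically, over a wide range of amplitudes, by McLean, Ma, Martin, Saffman and Yuen [2] and by McLean [3]. The first proof is due to Creedon, Nguyen and Strauss [4], for sufficiently small waves in deep water. Finite depth was treated in their sequel and by Jiao, Rodrigues, Sun and Yang [5], again for small waves.

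The proofs of longitudinal Benjamin–Feir and high-frequency instability are also for small amplitude. These are due to Bridges–Mielke, Nguyen–Strauss, Hur–Yang, Berti–Maspero–Ventura, and Berti–Corsi–Maspero–Ventura. For very steep waves there are the Tanaka–Saffman exchange of stability at energy extrema and the Morse-index results of Plotnikov and Buffoni–Dancer–Toland.

I know of no earlier instability theorem covering all amplitudes. **The new result is the removal of every amplitude restriction in deep water**, with no nondegeneracy hypothesis, exceptional set or numerical input. The literature is cited from memory.

### Method

Haragus and Wahlén [1] treat the transverse wavenumber as the spectral parameter. A *simple* eigenvalue at $\lambda=0$ stays real for small real $\lambda$, and this produces a growing mode. Related criteria are due to Rousset–Tzvetkov [6] and Godey. In [1], simplicity comes from a small-amplitude expansion that splits a cosine–sine pair.

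We use the same principle, but split the pairs at large $k$. We move the neutral-mode equation into the complex plane, close to a singularity of the wave. There it reduces to Bessel's equation of order $2/5$, whose nonzero reflection coefficient rules out a double eigenvalue.

The complex translation is in the spirit of Aguilar–Combes, and the use of complex singularities follows the theory of above-barrier reflection of Pokrovskii–Khalatnikov. The square-root singularity of Stokes waves and their continuation by an ODE go back to Grant, Tanveer and Plotnikov–Toland [7]. All the facts we need about this continuation are proved below.

## 2. A simple neutral mode gives instability

We use the following standard fact twice.

**Lemma 1.** *Let $T(z)$ be a holomorphic family of Fredholm operators on a connected open set $D\subset\mathbb C$. For each $j$, the set $\{z:\dim\ker T(z)\ge j\}$ either equals $D$ or has no accumulation point in $D$.*

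*Proof.* Locally, Lyapunov–Schmidt reduction identifies the kernel with that of a finite holomorphic matrix. The set is therefore locally the common zero set of certain minors. Its accumulation points form an open and closed subset of $D$. ∎

The pressure is superharmonic, constant on $S$, and tends to $+\infty$ at depth. Hopf's lemma gives $a>0$. On $v=0$, put $J=|Z'|=1/q$ and
$$p:=aJ^3=gJ^2\operatorname{Re}Z'+\partial_u\arg Z'>0. \tag{3}$$
The formula follows from $P=\text{const}-\frac12|Z'|^{-2}-g\operatorname{Im}Z$.

Let $H^j_\pm$ be the Sobolev space of functions with $\phi(u+2\pi)=\pm\phi(u)$. For $k>0$ define $G_k\phi=\Phi_v|_{v=0}$, where $\Phi$ is the decaying solution of $\Delta\Phi=k^2|Z'|^2\Phi$ in $v<0$ with trace $\phi$. The operator $G_k$ is real, symmetric, of order one, and analytic in $k$. Integrating over one period,
$$\langle G_k\phi,\phi\rangle=\min_{\Phi|_{v=0}=\phi}\iint\big(|\nabla\Phi|^2+k^2|Z'|^2|\Phi|^2\big).$$
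Hence, for $\phi\neq0$,
$$\partial_k\langle G_k\phi,\phi\rangle>0,\qquad \langle G_k\phi,\phi\rangle\ge k\,(\inf|Z'|)\,\|\phi\|^2. \tag{4}$$

With $\psi=h/J$ and $D_\lambda=\partial_u+\lambda J^2$, problem (2) becomes
$$D_\lambda\psi=G_k\phi,\qquad D_\lambda\phi=-p\psi. \tag{5}$$
Equivalently, $\mathcal L(\lambda,k)\phi=0$, where
$$\mathcal L(\lambda,k)=-D_\lambda p^{-1}D_\lambda-G_k:H^2_\pm\to H^0_\pm$$
is Fredholm. Put $L_k=\mathcal L(0,k)$.

**Proposition 2.**

(a) *There are arbitrarily large $k$ with $\ker L_k\ne0$.*

(b) *If $\dim\ker L_{k_0}=1$, then (5) has a nonzero smooth solution with $\lambda>0$ for every $k$ in an open interval with endpoint $k_0$.*

*Proof.* (a) The operator $L_k$ is self-adjoint and bounded below, with compact resolvent. Its ordered eigenvalues $\mu_j(k)$ are continuous in $k$. For fixed $k$ they tend to $+\infty$ with $j$. For fixed $j$ they tend to $-\infty$ as $k\to\infty$, by (4). The intermediate value theorem gives (a).

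(b) Let the real function $\phi_0$ span the kernel. In real function spaces, consider
$$\mathcal L(\lambda,k)(\phi_0+\tilde\phi)=0,\qquad\tilde\phi\perp\phi_0 .$$
At $(\lambda,k,\tilde\phi)=(0,k_0,0)$, the derivative in $(k,\tilde\phi)$ is
$$(\dot k,\dot\phi)\mapsto L_{k_0}\dot\phi-\dot k\,(\partial_kG_k)|_{k_0}\phi_0 .$$
This is an isomorphism by (4). The implicit function theorem gives a real-analytic $k(\lambda)$, with $k(0)=k_0$, such that $\mathcal L(\lambda,k(\lambda))$ has a kernel. Its elements are smooth by elliptic regularity.

Suppose $k(\lambda)$ is constant. By Lemma 1, $\mathcal L(\lambda,k_0)$ then has a kernel for every $\lambda$. For $\lambda\ge1$ we have $\operatorname{Re}\langle D_\lambda\phi,\phi\rangle\ge c\lambda\|\phi\|^2$, so $\lambda\|\phi\|+\|\phi_u\|\le C\|D_\lambda\phi\|$. Thus (5) gives
$$\|\phi\|_{H^1}\le C\|\psi\|\le C'\lambda^{-1}\|\phi\|_{H^1},$$
which forces $\phi=0$ for large $\lambda$. So $k(\lambda)$ is nonconstant, and hence strictly monotone on some $[0,\lambda_0)$. ∎

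The Theorem follows at once from Proposition 2 and the next statement, whose proof occupies Sections 3–5.

**Proposition 3.** *For every Stokes wave and either sign, $\dim\ker L_k\le1$ for all sufficiently large $k$.*

## 3. The wave in the complex domain

Put $F(w)=\overline{Z'(\bar w)}=re^{i\alpha}$. This function is holomorphic, periodic and zero-free near the closed upper half-plane. Also $F\to1$ and $F'\to0$ as $v\to+\infty$.

On the real axis put $E=J^{-2}$. There,
$$Z'=\frac1{FE},\qquad E'=ig\Big(\frac1{FE}-F\Big),\qquad p=\frac{gF}{E}+\frac{iF'}{F}. \tag{6}$$
The second identity is the derivative of (1). In the third, the right side has real part (3), and its imaginary part $\partial_u\log J-gJ^2\operatorname{Im}Z'$ vanishes by (1).

We use (6) to continue $E$, $Z'$ and $p$ into
$$\Sigma=\{0<u<\pi,\ v>0\}.$$
We have $\alpha=0$ on the vertical sides and $0<\alpha<\pi/2$ on the open base. Hence $0<\alpha<\pi/2$ in $\Sigma$. Hopf's lemma and the identity $r_v/r=-\alpha_u$ give, for $v>0$,
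$$r_v<0\ \text{ on }u=0,\qquad r_v>0\ \text{ on }u=\pi. \tag{7}$$

The maximum principle is used in Lindelöf's form, which allows finitely many exceptional boundary points for harmonic functions bounded above. The symbol $[\tau]$ denotes any function of $\tau$ that is holomorphic near $0$ and positive at $0$. All powers are principal.

**Lemma 4.** *There is a point $w_*=iv_*$, with $v_*>0$, such that $E$ extends continuously to $\overline\Sigma$ and analytically at each point other than $w_*$. With $\Gamma=\{iv:v>v_*\}$, the following hold.*

(a) *$E$ lies in the open first quadrant on $\Sigma\cup\Gamma$ and is positive on $\partial\Sigma\setminus\overline\Gamma$. On the segment $[0,w_*]$ we have $r^2E\le1$.*

(b) *Near $w_*$ we have $E=\tau[\tau]$, where $\tau=(i(w-w_*))^{1/2}$.*

(c) *$1/E$ is bounded outside each neighbourhood of $w_*$, and $E(\pi+iv)\le C(1+v)$.*

*Proof.* On vertical rays we solve
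$$E_v=g\big(F-1/(FE)\big). \tag{8}$$
As long as the solution is finite and nonzero, existence and uniqueness for holomorphic ODEs show that it is an analytic continuation, consistent between neighbouring rays. Note that
$$\partial_v\operatorname{Im}E^2=2g\big(\operatorname{Im}(FE)+r^{-1}\sin\alpha\big). \tag{9}$$

*Interior rays.* For $0<u<\pi$, the right side of (9) is positive when $E$ is in the closed first quadrant. So $E$ enters the open quadrant, and $\operatorname{Im}E^2$ then increases. Thus $E$ cannot reach the boundary of the quadrant, including $0$. By (8) it grows at most linearly, so it exists for all $v$.

*The sides.* Here $E$ is real. With $\chi=r^2E$,
$$E_v=gr(1-1/\chi),\qquad \chi_v=2\frac{r_v}r\chi+\frac{gr^3}{\chi}(\chi-1),\qquad\chi(0)=1 .$$
While $\chi>0$, both $\chi-1$ and $\chi_v$ therefore have the sign of $r_v$. By (7), on $u=\pi$ the function $E$ increases to infinity with bounded derivative. On $u=0$ we have $\chi\le 1$, and $E$ decreases to zero at a finite height $v_*$.

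*Near $w_*$.* The inverse equation
$$\frac{dw}{dE}=\frac{F(w)E}{ig\,(1-F(w)^2E)}$$
is regular at $(E,w)=(0,w_*)$. It gives $i(w-w_*)=E^2[E]$, and (b) follows.

*The ray $\Gamma$.* Just above $w_*$, the boundary value from $\Sigma$ has $\operatorname{Im}E>0$ by (b), and $\operatorname{Re}E\ge0$ by continuity. On $\Gamma$, (9) reads $\partial_v\operatorname{Im}E^2=2gr\operatorname{Im}E$. The argument for interior rays applies and completes (a).

*The lower bound.* Choose $v_1>v_*$ such that $|F-1|\le1/4$ for $v\ge v_1$ and $E(\pi+iv_1)>2$. When $v\ge v_1$ and $\operatorname{Re}E\ge2$, equation (8) gives $\operatorname{Re}E_v\ge g(\frac34-\frac23)>0$. So $|E|\ge2$ for $v\ge v_1$ on rays near $u=\pi$. On the remaining rays, $|E|^2\ge\operatorname{Im}E^2\ge c>0$ for $v\ge v_1$, by compactness at $v=v_1$ and monotonicity. This proves (c). ∎

Write $\beta=\arg E$. On the positive imaginary axis put $m=-r_v/r=\alpha_u>0$.

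**Lemma 5.** *We have $0\le\alpha+\beta<\pi/2$ on $\overline\Sigma\setminus\{w_*\}$. On the positive imaginary axis,*
$$m\le\frac1{2v},\qquad m<gr^3. \tag{10}$$

*Proof.* The function $\Theta=-\arg Z'$ is now bounded and harmonic on the full strip $0<u<\pi$. It equals $\alpha+\beta$ for $v\ge0$, and $\alpha(\bar w)$ for $v\le0$. Its boundary values lie in $(0,\pi/2)$ on $\Gamma$ and vanish off $\overline\Gamma$. The maximum principle gives
$$0<\Theta<\tfrac12\arg(iw)\qquad(0<u<\pi).$$
This proves the first claim. It also gives $|\alpha|<\pi/4$ on the real axis, and $\alpha(u+iv)\le\frac12\arctan(u/v)$ in $\Sigma$. Letting $u\downarrow0$ yields $m\le1/(2v)$.

On the real axis, (6) and $1/E=|F|^2$ give $iF'/F^3=pF^{-2}-g\bar F$. Therefore
$$\operatorname{Re}\big(gF+iF'/F^3\big)=p\,r^{-2}\cos2\alpha>0$$
there. The left side is bounded and harmonic, so it is positive in the upper half-plane. On the imaginary axis it equals $gr-m/r^2$. ∎

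**Lemma 6.** *The function $N=pE^{-1/2}$ is positive on $\partial\Sigma\setminus\overline\Gamma$, and $\operatorname{Im}N<0$ on $\Sigma\cup\Gamma$.*

*Proof.* On the base, use (3). On $u=\pi$ we have $p=gr/E+r_v/r>0$. On $u=0$ below $w_*$ we have $p=gr/E-m\ge gr^3-m>0$.

On $\Gamma$ we have $N=grE^{-3/2}-mE^{-1/2}$, so
$$\operatorname{Im}N=-|E|^{-3/2}\sin(\beta/2)\,\big(gr(1+2\cos\beta)-m|E|\big). \tag{11}$$
Write $E=X+iY$. By (8), $X_v\le gr$ and $(Y^2)_v\le2g/r$ on $\Gamma$. The function $r$ decreases, while $r\sqrt v$ is nondecreasing by (10). Integrating from $v_*$ gives
$$X\le2gvr,\qquad Y^2\le2gv/r .$$
By (10), $mX\le gr$ and $m^2Y^2\le gm/r\le g^2r^2$. Hence
$$m|E|=mX\cos\beta+mY\sin\beta<gr(1+2\cos\beta),$$
and (11) is negative.

Finally, $N$ is bounded away from $w_*$ and is $O(|w-w_*|^{-3/4})$ near $w_*$. Apply the maximum principle to $\operatorname{Im}N-\epsilon\operatorname{Re}\,(w-w_*)^{-7/8}$ and let $\epsilon\downarrow0$. This gives $\operatorname{Im}N\le0$ in $\Sigma$, and the strong maximum principle makes the inequality strict. ∎

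Now introduce the coordinate
$$\sigma(w)=\int_0^wN^{1/2}\,dw,\qquad \ell=\int_0^{2\pi}\sqrt{pJ}\,du,\qquad iH=\sigma(w_*).$$
Here $0<H<\infty$. Regard
$$A=Z'N^{-1/2},\qquad B=FN^{-1/2}$$
as functions of $\sigma$. For real $\sigma$ we have $A=dZ/d\sigma$ and $B=\bar A$.

**Proposition 7.** *There are $\delta_0>0$ and $\vartheta<\pi/2$ such that $A$ and $B$ extend as $\ell$-periodic, zero-free functions, holomorphic at every point of $-\delta_0\le\operatorname{Im}\sigma\le H$ except $iH+\ell\mathbb Z$, with*
$$|\arg A|\le\vartheta,\qquad|\arg B|\le\vartheta. \tag{12}$$
*In this strip near $iH$, with $\zeta=i(\sigma-iH)$,*
$$A=\zeta^{-1/5}[\zeta^{4/5}],\qquad B=\zeta^{3/5}[\zeta^{4/5}]. \tag{13}$$

*Proof.* By Lemma 6, $\gamma=-\arg\sigma'$ lies in $[0,\pi/2)$ on $\overline\Sigma\setminus\{w_*\}$. Thus $\operatorname{Re}\sigma'>0$, and $\sigma$ is injective on the convex set $\overline\Sigma$.

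The base maps onto $[0,\ell/2]$, and $[0,w_*]$ maps onto $[0,iH]$. On $\Gamma$ we have $\operatorname{Im}\sigma>H$, since $\partial_v\operatorname{Im}\sigma=\operatorname{Re}\sigma'>0$. On $u=\pi$ we have $N\ge grE^{-3/2}$, so $\sigma'\ge c(1+v)^{-3/4}$. This side therefore maps onto $\ell/2+i[0,\infty)$. Since $\partial_u\operatorname{Im}\sigma\le0$, it follows that $\operatorname{Im}\sigma\to\infty$ uniformly as $v\to\infty$.

Truncate $\Sigma$ at a large height. The image of its boundary avoids the open rectangle $(0,\ell/2)+i(0,H)$, while the image of its interior meets that rectangle. By connectedness, the rectangle lies in the image.

So $\sigma^{-1}$ is continuous on the closed rectangle and analytic except at $iH$. The functions $A$ and $B$ are real on its vertical sides. Schwarz reflection extends them periodically to the strip.

Near $w_*$, Lemma 4(b) and (6) give $\sigma'=\tau^{-3/4}[\tau]$. Since $d\zeta/d\tau=2\tau\sigma'$, we get $\zeta=\tau^{5/4}[\tau]$, and hence $\tau=\zeta^{4/5}[\zeta^{4/5}]$. Also $A=\tau^{-1/4}[\tau]$ and $B=\tau^{3/4}[\tau]$. This proves (13).

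By Lemma 5, $\arg A=\gamma-(\alpha+\beta)$ lies in $(-\pi/2,\pi/2)$. The bounded harmonic function $\arg B=\alpha+\gamma$ has boundary values in $[0,\pi/2)$, because one summand vanishes on each part of $\partial\Sigma$. So it takes values in $[0,\pi/2)$ throughout.

At $iH$, (13) bounds the upper limits of $|\arg A|$ and $|\arg B|$ by $3\pi/10$. Compactness now gives (12), and continuity extends it slightly below the real axis. ∎

## 4. Moving the neutral-mode equation off the real axis

From now on, primes denote derivatives in $\sigma$. Put $b=A^{1/2}B^{1/2}$. On the real axis, $b=ds/d\sigma=\sqrt{J/p}$. The equation $L_k\phi=0$ therefore says that
$$\partial_n\Phi=f,\qquad\text{where } f:=-\phi''-(b'/b)\phi'. \tag{14}$$

Let $\mathcal G=(2\pi)^{-1}K_0(k|\mathbf x-\tilde{\mathbf x}|)$, where $K_j$ denotes the modified Bessel function. Take the normal derivative of Green's representation of $\Phi$. The single-layer jump relation and Maue's formula [8] give the classical identity
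$$\tfrac12f=k^2\int_S\mathcal G\,(n\cdot\tilde n)\,\phi\,d\tilde s-\partial_s\int_S\mathcal G\,\partial_{\tilde s}\phi\,d\tilde s+\int_S(\partial_n\mathcal G)\,f\,d\tilde s. \tag{15}$$
There is no contribution from infinity, because $\Phi$ and $\nabla\Phi$ are bounded and $\mathcal G$ decays exponentially.

For real $t$, let a superscript $+$ denote translation of the argument by $t$. Define
$$\langle A\rangle=\int_0^1A(\sigma+\theta t)\,d\theta,\qquad \rho=|t|\langle A\rangle^{1/2}\langle B\rangle^{1/2},\qquad \omega=\frac i{2t}\Big(\frac A{\langle A\rangle}-\frac B{\langle B\rangle}\Big).$$
For real $\sigma$, the chord from the point with parameter $\sigma$ to the point with parameter $\sigma+t$ is $t\langle A\rangle$. Its length is $\rho$, and the normal is $n=iA/b$. Using $K_0'=-K_1$, we rewrite (15) as
$$
\begin{aligned}
f=\frac1{\pi b}\int_{\mathbb R}\Big\{&\tfrac12k^2K_0(k\rho)\,(AB^++BA^+)\,\phi^+-K_0(k\rho)\,(\phi'')^+\\
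&+k\rho K_1(k\rho)\,(\partial_\sigma\log\rho)\,(\phi')^++k\rho K_1(k\rho)\,\omega\,b^+f^+\Big\}\,dt .
\end{aligned}\tag{16}
$$

The coefficients of (16) are holomorphic in $-\delta_0<\operatorname{Im}\sigma<H$. Indeed, (12) and convexity of the sector give
$$|\langle A\rangle|\ge\cos\vartheta\,\langle|A|\rangle,\qquad|\langle B\rangle|\ge\cos\vartheta\,\langle|B|\rangle,\qquad|\arg\rho|\le\vartheta. \tag{17}$$
We also have the standard bound
$$|K_0(z)|+|zK_1(z)|\le C|z|^{-1/2}e^{-c|z|}\qquad(|\arg z|\le\vartheta). \tag{18}$$

From here on, $x$ denotes a real variable along horizontal lines in the $\sigma$-plane. Let $C^j_\pm$ be the space of complex $C^j$ functions with $\phi(x+\ell)=\pm\phi(x)$. For $-\delta_0<\operatorname{Im}z<H$, define
$$T_k(z):C^2_\pm\to C^0_\pm$$
as the left side minus the right side of (16), with all coefficients, including those in $f$, evaluated at $\sigma=x+z$.

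**Lemma 8.** *For every such $z$, $\dim\ker T_k(z)\ge\dim\ker L_k$.*

*Proof.* The kernels in (16) are holomorphic in $z$ and continuous for $t\ne0$. By (17) and (18), they are dominated by an integrable function of $t$, uniformly in $x$ and locally uniformly in $z$. They therefore define compact operators on $C^0_\pm$ that depend holomorphically on $z$.

Thus $T_k(z)$ is $-\partial_x^2$ plus a compact operator, and it forms a holomorphic Fredholm family. For real $z$, translation by $z$ embeds $\ker L_k$ in $\ker T_k(z)$. Apply Lemma 1. ∎

## 5. Proof of Proposition 3

For large $k$, set
$$\varepsilon=k^{-1/2},\qquad z=i(H-\varepsilon),\qquad d(x)=\varepsilon+\operatorname{dist}(x,\ell\mathbb Z).$$
By Lemma 8, it suffices to show that $\dim\ker T_k(z)\le1$. All constants below are independent of $k$ and $x$. Proposition 7 gives
$$|A|\asymp d^{-1/5},\qquad|B|\asymp d^{3/5},\qquad|b|\asymp d^{1/5},\qquad|A'/A|+|B'/B|\le C/d. \tag{19}$$

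### Step 1. The integral equation is nearly an ODE

Let $\phi\in\ker T_k(z)$, and put
$$M=\sup_x|b|^{1/2}\big(|\phi|+\varepsilon|\phi'|+\varepsilon^2|\phi''|\big).$$
By (19), $|b|^{1/2}|f|\le CkM$. We claim that
$$|b|^{1/2}\,|f-k\phi|\le Cd^{-6/5}M. \tag{20}$$

*The region $|t|\ge\varepsilon/2$.* By (17) and (19), $|\langle A\rangle|\ge c$ and $|\langle B\rangle|\ge c\varepsilon^{3/5}$. Hence $k|\rho|\ge c\varepsilon^{-17/10}|t|$. Apart from the Bessel factors, all coefficients in (16) are bounded by fixed powers of $1/\varepsilon$. By (18), this region contributes $O(\varepsilon^jM)$ for every $j$. The same tail estimate holds with $b|t|$ in place of $\rho$.

*The region $|t|\le\varepsilon/2$.* Here $d(x+t)\asymp d(x)$. The ratios $A^+/A$, $\langle A\rangle/A$, $B^+/B$ and $\langle B\rangle/B$ are $1+O(|t|/d)$ and have modulus comparable to $1$. Consequently,
$$\rho=b|t|\big(1+O(|t|/d)\big),\qquad|\rho|\asymp|bt|,$$
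$$\tfrac12(AB^++BA^+)=b^2\big(1+O(|t|/d)\big),\qquad|\omega|+|\partial_\sigma\log\rho|\le C/d .$$

Fix $x$. Put $\delta=1/(k|b|)$ and $\mu=|b|^{-1/2}M$. By (18), both Bessel factors are bounded by
$$W(t)=C(|t|/\delta)^{-1/2}e^{-c|t|/\delta},\qquad\text{and}\qquad\int|t|^jW\,dt\le C_j\delta^{j+1}.$$
The segment from $k\rho$ to $kb|t|$ stays in the sector, with modulus comparable to $|t|/\delta$. Therefore
$$|K_0(k\rho)-K_0(kb|t|)|\le C(|t|/d)\,W(t).$$

The first term on the right of (16) is thus
$$\frac{k^2b}\pi\int_{|t|\le\varepsilon/2}K_0(kb|t|)\,\phi(x+t)\,dt+O\Big(\frac{\mu}{|b|d}\Big).$$
Insert $\phi(x+t)=\phi+t\phi'+O(kt^2\mu)$. The linear term integrates to zero. Since $\operatorname{Re}b>0$, we have $\int_{\mathbb R}K_0(kb|t|)\,dt=\pi/(kb)$. The first term therefore equals
$$k\phi+O\big(\mu|b|^{-2}+\mu|b|^{-1}d^{-1}\big).$$

The other three terms are bounded, respectively, by constants times
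$$\frac{\delta k\mu}{|b|}=\frac\mu{|b|^2},\qquad\frac{\delta\mu}{|b|d\varepsilon}\le\frac\mu{|b|^2},\qquad\frac{\delta k\mu}d=\frac\mu{|b|d}.$$
By (19), all these errors are $O(d^{-6/5}\mu)$. This proves (20).

### Step 2. Reduction to Bessel's equation

Put $U=b^{1/2}\phi$ and $M_1=\sup(|U|+\varepsilon|U'|)$. Since $\varepsilon|b'/b|\le C$, the definition of $f$ and (20) give $M\le CM_1+C\varepsilon^{4/5}M$. Hence $M\le CM_1$ for large $k$.

We have the exact identity
$$U''+(k-Q)U=-b^{1/2}(f-k\phi),\qquad Q=(b^{1/2})''/b^{1/2}.$$
By (13), $b^{1/2}=\zeta^{1/10}[\zeta^{4/5}]$ near $iH$. Since $\sigma-iH=x-i\varepsilon$, it follows that
$$Q=-\frac{9}{100\,(x-i\varepsilon)^2}+O(d^{-6/5})\qquad(|x|\le\ell/2).$$

Set $\xi=x/\varepsilon$, $R=\ell/(2\varepsilon)$ and $V(\xi)=(U,\varepsilon U')^{T}(\varepsilon\xi)$. Because $\varepsilon\int_{-\ell/2}^{\ell/2}d^{-6/5}dx\le C\varepsilon^{4/5}$, we obtain
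$$\frac{dV}{d\xi}=\begin{pmatrix}0&1\\-1-\dfrac{9}{100(\xi-i)^2}&0\end{pmatrix}V+\mathbf e,\qquad\int_{-R}^R|\mathbf e|\,d\xi\le C\varepsilon^{4/5}\sup|V|. \tag{21}$$
The function $b^{1/2}$ is periodic, so $V(R)=\pm V(-R)$.

Let $\Pi(\xi,\xi')$ be the propagator of (21) with $\mathbf e=0$. It does not depend on $k$. It is uniformly bounded, because the matrix is a rotation generator plus an integrable term. For large $k$, Duhamel's formula gives
$$\sup|V|\le C|V(-R)|,\qquad\big|(\Pi(R,-R)\mp I)\,V(-R)\big|\le C\varepsilon^{4/5}|V(-R)|.$$

The first inequality shows that the linear map $\phi\mapsto V(-R)\in\mathbb C^2$ is injective on $\ker T_k(z)$. If this kernel has dimension at least two, the map is onto. The second inequality then yields
$$\|\Pi(R,-R)\mp I\|\le C\varepsilon^{4/5}. \tag{22}$$

### Step 3. Bessel's equation has nonzero reflection

Let $\nu=2/5$, so that $\frac14-\nu^2=\frac9{100}$. Put $\kappa=\xi-i$ and
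$$U_0(\xi)=e^{i(\nu\pi/2+\pi/4)}\,(\pi\kappa/2)^{1/2}H^{(1)}_\nu(\kappa),\qquad-\pi<\arg\kappa<0 .$$
Then $V_0=(U_0,\partial_\xi U_0)^T$ is a bounded solution of (21) with $\mathbf e=0$.

The Hankel functions satisfy the connection formula [9]
$$H^{(1)}_\nu(e^{-i\pi}\kappa)=2\cos(\pi\nu)H^{(1)}_\nu(\kappa)+e^{-i\pi\nu}H^{(2)}_\nu(\kappa).$$
Together with their standard large-argument expansions, this gives
$$U_0=\begin{cases}e^{i\kappa}+o(1),&\xi\to+\infty,\\ e^{i\kappa}-2i\cos(\pi\nu)\,e^{-i\kappa}+o(1),&\xi\to-\infty.\end{cases}$$
These expansions may be differentiated. Hence, as $R\to\infty$,
$$(\partial_\xi U_0-iU_0)(R)\to0,\qquad\big|(\partial_\xi U_0-iU_0)(-R)\big|\to4e^{-1}\cos(2\pi/5)\neq0 .$$

If (22) held along a sequence $k\to\infty$, we would have $V_0(R)=\pm V_0(-R)+o(1)$ along that sequence. This contradicts the two limits above. Therefore $\dim\ker T_k(z)\le1$ for all large $k$, which proves Proposition 3 and the Theorem. ∎

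## 6. Scope

The Theorem establishes linear instability for every smooth deep-water Stokes wave. It gives no lower bound on the growth rates and does not identify the fastest-growing mode. Finite depth, the limiting wave with a corner, and nonlinear instability are not treated.
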